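\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\Hr}{\mathcal H}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Howe--Moore property for groups satisfying Ol'shanskii's factorization along paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
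\maketitle

\begin{abstract}
By iterating Ol'shanskii's factorization along paths, we obtain a class of totally disconnected locally compact groups in which the Howe--Moore property is equivalent to the compactness of all proper open subgroups. We then apply this criterion to trees and buildings. The simple Burger--Mozes group $U(F)^+$ has the Howe--Moore property if and only if $F$ is primitive; the property was previously known only for $2$-transitive $F$. We also determine which Weyl-transitive groups on locally finite thick buildings have the property, removing the lower bound on the thickness from a theorem of Caprace and Thom.
\end{abstract}

Throughout, locally compact groups are Hausdorff and second-countable, ``t.d.l.c.'' abbreviates totally disconnected locally compact, and all representations are unitary and strongly continuous.

\tableofcontents

\section{Introduction}\label{intro}

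\subsection{Motivation}

A representation $\pi$ of a locally compact group $G$ is called:
\begin{itemize}
\item \textbf{mixing} if all its matrix coefficients vanish at infinity.
\item \textbf{weakly mixing} if it has no non-zero finite-dimensional subrepresentation.
\end{itemize}
The group $G$ has the \textbf{Howe--Moore property} if every representation of $G$ without non-zero invariant vectors is mixing. Every ergodic probability-preserving action of such a group is mixing, which makes the property a basic tool in ergodic theory and rigidity. It was established by Howe and Moore \cite{HM79} for simple algebraic groups over local fields. Lubotzky--Mozes \cite{LM92} and Burger--Mozes \cite{BM00b} proved it for closed topologically simple groups of tree automorphisms that are $2$-transitive on the boundary. A common proof, based on a Cartan decomposition and on Mautner's phenomenon, is given in \cite{Cio15}. Recently, Caprace and Thom \cite{CT26} added the Weyl-transitive groups without non-trivial compact quotients on buildings of minimal non-spherical type. Their result requires a lower bound on the thickness, which for Kac--Moody groups excludes the smallest finite fields.

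There is an elementary obstruction: in a Howe--Moore group, every proper open subgroup is compact (see \cite{CCL11} or Section \ref{sec:open}). One would like to know when it is the only one. The standard test case comes from the universal groups of Burger and Mozes \cite{BM00a}. Let $d\geq3$ and let $F\leq\Sym(d)$ be transitive and generated by its point stabilizers. The largest type-preserving group of automorphisms of the $d$-regular tree with local action $F$ is a non-discrete compactly generated simple group $U(F)^+$. It is $2$-transitive on the boundary exactly when $F$ is $2$-transitive. On the other hand, Caprace and De Medts \cite{CDM11} showed that its proper open subgroups are all compact exactly when $F$ is primitive. This leaves the following question.

\begin{problem*}
Does $U(F)^+$ have the Howe--Moore property when $F$ is primitive but not $2$-transitive?
\end{problem*}

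Ciobotaru studied this problem and proved that the parabolically induced representations of these groups are mixing \cite{Cio19}. The usual tools go no further. These groups lack the Cartan decomposition used in \cite{Cio15}. They act properly on trees, so property (T) is unavailable. They are also not of type I \cite{HR19}, so one cannot hope to list their irreducible representations. We answer the question affirmatively.\footnote{To the author's recollection, a version of the preprint \cite{Cio16} announced a negative answer. Theorem \ref{thmC} is incompatible with that announcement.}

Our starting point is the mechanism behind Ol'shanskii's classification of cuspidal representations \cite{Ols77}, as axiomatized by Semal \cite{Sem23}. Suppose that compact open subgroups satisfy
\begin{equation}\label{eq:ols}
W\subseteq VU.
\end{equation}
Then the inner product of a $U$-invariant vector with a $V$-invariant vector does not change when the first is averaged over $W$. In \cite{Sem23} this is applied once, with a subgroup $W\supseteq U$ so large that it has no non-zero invariant vector, and it yields compactly supported matrix coefficients. For $U(F)^+$, that argument does not reach the representations with a vector fixed by the fixator of an edge.

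We drop the requirement $W\supseteq U$ and apply \eqref{eq:ols} at every step of a long path. The averages no longer vanish, but a matrix coefficient at a distant element becomes a coefficient of a long product of orthogonal projections. It remains to prove that these products converge strongly. Infinite products of projections can fail to do so, even when only three projections are involved \cite{Pas12,KM14}. We obtain convergence, without any spectral gap, by adapting Sakai's argument for quasi-periodic products \cite{Sak95} to a moving frame.

\subsection{The axiomatic framework}\label{sec:framework}

A \textbf{path} of length $n$ in a graph is a sequence $(x_0,\dots,x_n)$ of vertices in which consecutive terms are adjacent. It is \textbf{simple} if its terms are distinct. Infinite paths $(x_i)_{i\geq0}$ are defined in the same way. We write $G_x$ for the stabilizer of $x$ in a group $G$.

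\begin{definition}
Let $G$ be a t.d.l.c.\ group. A \textbf{covariant family} for $G$ consists of:
\begin{enumerate}
\item a connected locally finite graph $\Gamma$ on which $G$ acts with compact open vertex stabilizers and finitely many orbits of vertices.
\item an open subgroup $U_x\leq G_x$ for each vertex $x$, such that $gU_xg^{-1}=U_{gx}$ for all $g\in G$.
\end{enumerate}
\end{definition}

A group with a covariant family is compactly generated, and it is non-compact if and only if $\Gamma$ is infinite.

\begin{definition}\label{def:facto}
A path $(x_0,\dots,x_n)$ of $\Gamma$ \textbf{factorizes} if
\[
U_{x_0}U_{x_1}\cdots U_{x_n}=U_{x_0}U_{x_n}.
\]
The family \textbf{factorizes} if any two vertices are joined by a path that factorizes. The family is \textbf{generating} if there is an integer $R\geq1$ such that $U_{x_0},\dots,U_{x_R}$ generate $G$ for every simple path $(x_0,\dots,x_R)$.
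\end{definition}

\begin{remark}\label{rem:ols}
By induction on $n$, a path factorizes as soon as it satisfies Ol'shanskii's inclusions
\[
U_{x_i}\subseteq U_{x_0}U_{x_{i+1}}\qquad(0<i<n).
\]
This is what we verify in the applications. For reductive $p$-adic groups, the corresponding identities between idempotents are a central axiom in \cite{MS10}.
\end{remark}

\begin{example}
Let $G=U(F)^+$. Take the edges of the tree as the vertices of $\Gamma$, two distinct edges being adjacent when they meet, and let $U_e$ be the fixator of $e$. An element of $U_e$ is a product of two elements, each acting on only one side of $e$. Hence the edges along a geodesic satisfy the inclusions of Remark \ref{rem:ols}. We show in Section \ref{sec:BM} that this family is generating when $F$ is primitive.
\end{example}

\subsection{Main results and structure of the paper}

The paper has two parts. The first one (Chapter \ref{chap:A}) proves the general criterion.

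\begin{theoremletter}\label{thmA}
Let $G$ be a non-compact t.d.l.c.\ group with a covariant family that factorizes. Consider the following statements:
\begin{enumerate}
\item[\rm(1)] $G$ has the Howe--Moore property.
\item[\rm(2)] Every proper open subgroup of $G$ is compact.
\item[\rm(3)] The family is generating and $G$ has no proper open subgroup of finite index.
\end{enumerate}
Then ${\rm(3)}\Rightarrow{\rm(1)}\Rightarrow{\rm(2)}$, and the three statements are equivalent if $G$ has no compact open normal subgroup. Moreover, whenever the family is generating, every weakly mixing representation of $G$ is mixing.
\end{theoremletter}

\begin{remark}
The equivalence says nothing about discrete groups, in which the trivial subgroup is compact, open and normal. We also do not know whether (1) and (2) are equivalent for all non-discrete compactly generated topologically simple t.d.l.c.\ groups: our proof needs the factorization.
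\end{remark}

The second part contains the applications. Chapter \ref{chap:trees} deals with the independence properties ${\rm IP}_k$ of Banks, Elder and Willis \cite{BEW15}, recalled in Definition \ref{def:IPk}.

\begin{theoremletter}\label{thmB}
Let $T$ be a locally finite tree. Let $G\leq\Aut(T)$ be a closed subgroup that contains a hyperbolic element and satisfies ${\rm IP}_k$ for some $k\geq1$. Then $G$ has the Howe--Moore property if and only if every proper open subgroup of $G$ is compact. In that case, every ergodic probability-preserving action of $G$ is mixing of all orders.
\end{theoremletter}

For the Tits independence property ${\rm IP}_1$, the answer can be read from two finite permutation groups.

\begin{theoremletter}\label{thmC}
Let $T$ be a $(d_0,d_1)$-semi-regular tree with $d_0,d_1\geq3$. Let $G\leq\Aut(T)$ be a closed, type-preserving and edge-transitive subgroup satisfying ${\rm IP}_1$. Then $G$ has the Howe--Moore property if and only if its two local actions are primitive and not regular.
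\end{theoremletter}

\begin{corollary*}
Let $d\geq3$ and let $F\leq\Sym(d)$ be transitive and generated by its point stabilizers. Then $U(F)^+$ has the Howe--Moore property if and only if $F$ is primitive.
\end{corollary*}

The smallest new example is given by the dihedral group of order $10$ acting on five points. To our knowledge, these are the first Howe--Moore groups acting properly and cocompactly on a thick tree without being $2$-transitive on its boundary.

Chapter \ref{chap:buildings} deals with buildings. A Coxeter system $(W,S)$ with $S$ finite is \textbf{minimal non-spherical} if $W$ is infinite and $W_J=\langle J\rangle$ is finite for every $J\subsetneq S$.

\begin{theoremletter}\label{thmD}
Let $\Delta$ be a locally finite thick building of type $(W,S)$, with $S$ finite and $W$ infinite. Let $G$ be a t.d.l.c.\ group acting Weyl-transitively on $\Delta$ by type-preserving automorphisms, with compact open chamber stabilizers. Then $G$ has the Howe--Moore property if and only if:
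\begin{enumerate}
\item[\rm(i)] $(W,S)$ is minimal non-spherical, and
\item[\rm(ii)] $G$ has no proper open subgroup of finite index.
\end{enumerate}
Under {\rm(i)} alone, every weakly mixing representation of $G$ is mixing.
\end{theoremletter}

For sufficiently large thickness, the Howe--Moore property in Theorem \ref{thmD} is due to Caprace and Thom \cite{CT26}. What is new is that three chambers per panel suffice. In particular, a topologically simple complete Kac--Moody group of non-spherical type over \emph{any} finite field has the Howe--Moore property exactly when its type is minimal non-spherical. For the simplicity of these groups, see \cite{Rem04,Mar14}.

\part{Ol'shanskii's factorization along paths}

\section{Proof of Theorem \ref{thmA}}\label{chap:A}

In this chapter, $G$ is a non-compact t.d.l.c.\ group with a covariant family $(\Gamma,(U_x))$. Given a representation $\pi$ on $\Hr$ and a compact subgroup $K$ with Haar probability measure $\mathrm dk$, we let $P_K=\int_K\pi(k)\,\mathrm dk$. This is the orthogonal projection onto the space $\Hr^K$ of $K$-invariant vectors. We abbreviate $P_{U_x}$ to $P_x$.

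\subsection{Direct consequences of the factorization}

We first translate Definition \ref{def:facto} into an identity between projections.

\begin{lemma}\label{lem:proj}
Suppose that the family factorizes. Then any two vertices are joined by a simple path $(x_0,\dots,x_n)$ such that, in every representation,
\[
P_{x_n}P_{x_{n-1}}\cdots P_{x_0}=P_{x_n}P_{x_0}.
\]
\end{lemma}

\begin{proof}
Erasing a loop from a path can only shrink the set $U_{x_0}U_{x_1}\cdots U_{x_n}$, and this set always contains $U_{x_0}U_{x_n}$. A shortest factorizing path between two given vertices is therefore simple. Consider such a path and let $u_i\in U_{x_i}$. Taking inverses in the factorization gives $u_n\cdots u_0\in U_{x_n}U_{x_0}$, so that
\[
P_{x_n}\pi(u_n\cdots u_0)P_{x_0}=P_{x_n}P_{x_0}.
\]
The claim follows by integrating over $u_0,\dots,u_n$.
\end{proof}

\subsection{A second order estimate}

Suppose that the family is generating. Since $\Gamma$ contains simple paths of every length, $G$ is generated by a set $Q$ that is a finite union of compact open subgroups. We fix such a set. It is a symmetric open neighbourhood of the identity, so every compact subset of $G$ lies in some power $Q^L$. For a representation $\pi$ and a vector $\xi$, we set
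\[
D(\xi)=\sup_{q\in Q}\|\xi-\pi(q)\xi\|.
\]
This is a continuous seminorm, and it vanishes exactly on the $G$-invariant vectors. The next lemma is a form of the sector condition for centered random walks (compare \cite{Mat06}).

\begin{lemma}\label{lem:sector}
For all $g\in Q^L$ and all vectors $\xi,\eta$, we have
\[
|\langle\xi-\pi(g)\xi,\eta\rangle|\leq L^2D(\xi)D(\eta).
\]
\end{lemma}

\begin{proof}
Write $g=q_1\cdots q_L$, where each $q_j$ lies in a compact subgroup $K_j\subseteq Q$, and put $h_j=q_1\cdots q_{j-1}$. Then
\[
\xi-\pi(g)\xi=\sum_{j=1}^L\pi(h_j)\big(\xi-\pi(q_j)\xi\big).
\]
The vector $\xi-\pi(q_j)\xi$ is orthogonal to $\Hr^{K_j}$. Hence
\[
\langle\xi-\pi(g)\xi,\eta\rangle=\sum_{j=1}^L\big\langle\xi-\pi(q_j)\xi,\ \pi(h_j^{-1})\eta-P_{K_j}\eta\big\rangle.
\]
We have $\|\pi(h_j^{-1})\eta-\eta\|\leq(j-1)D(\eta)$ and $\|\eta-P_{K_j}\eta\|\leq D(\eta)$. The $j$-th term thus has modulus at most $jD(\xi)D(\eta)$.
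\end{proof}

\subsection{Products of projections along a path}

We come to the main step. It does not use the factorization. The choice of the index $k$ at the end of the proof is the idea that we borrow from \cite{Sak95}.

\begin{proposition}\label{prop:main}
Suppose that the family is generating. Let $\pi$ be a representation of $G$ without non-zero invariant vectors and let $(x_i)_{i\geq0}$ be an infinite simple path. Then, for every vector $\xi$,
\[
\|P_{x_n}\cdots P_{x_1}P_{x_0}\xi\|\xrightarrow[n\to\infty]{}0.
\]
\end{proposition}

\begin{proof}
Put $\xi_i=P_{x_i}\cdots P_{x_0}\xi$ and $\delta_i=\|\xi_i-\xi_{i+1}\|$. Since $\xi_{i+1}$ is an orthogonal projection of $\xi_i$, we have $\delta_i^2=\|\xi_i\|^2-\|\xi_{i+1}\|^2$. Hence $\|\xi_i\|^2$ decreases to a limit $a\geq0$ and
\begin{equation}\label{eq:delta}
\sum_{i\geq0}\delta_i^2\leq\|\xi\|^2.
\end{equation}
Let $Y$ be a finite set of vertices meeting every $G$-orbit, and choose $g_i\in G$ with $g_ix_i\in Y$. We set
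\[
\zeta_i=\pi(g_i)\xi_i\qquad\text{and}\qquad d_i=D(\zeta_i).
\]
We will show that $(\zeta_i)$ converges in norm to an invariant vector.

\medskip\noindent\emph{Step 1: the sequence $(d_i)$ is square-summable.}
Let $R$ be as in Definition \ref{def:facto}. There are finitely many simple paths $(y_0,\dots,y_R)$ with $y_0\in Y$. For each of them, $U_{y_0}\cup\dots\cup U_{y_R}$ is a symmetric open generating set containing the identity. As $Q$ is compact, there is an integer $M$ such that
\begin{equation}\label{eq:M}
Q\subseteq(U_{y_0}\cup\dots\cup U_{y_R})^M
\end{equation}
for all these paths.

Fix $i$ and put $\sigma_i=\delta_i+\dots+\delta_{i+R-1}$. For $i\leq j\leq i+R$, the vector $\pi(g_i)\xi_j$ is $U_{g_ix_j}$-invariant and lies at distance at most $\sigma_i$ from $\zeta_i$. Each element of $U_{g_ix_j}$ therefore moves $\zeta_i$ by at most $2\sigma_i$. Applying \eqref{eq:M} to the path $(g_ix_i,\dots,g_ix_{i+R})$ gives $d_i\leq2M\sigma_i$. By the Cauchy--Schwarz inequality and \eqref{eq:delta},
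\begin{equation}\label{eq:l2}
\sum_{i\geq0}d_i^2\leq4M^2R^2\|\xi\|^2.
\end{equation}

\medskip\noindent\emph{Step 2: a bound on the increments.}
By construction,
\[
\zeta_{i+1}=\int_{U_{x_{i+1}}}\pi(g_{i+1}ug_i^{-1})\zeta_i\,\mathrm du.
\]
For $u\in U_{x_{i+1}}$, the element $g_{i+1}ug_i^{-1}$ sends $g_ix_{i+1}$, which is adjacent to a vertex of $Y$, to $g_{i+1}x_{i+1}\in Y$. The elements of $G$ sending some neighbour of $Y$ into $Y$ form a compact set, and this set lies in some $Q^L$. Lemma \ref{lem:sector} now gives
\begin{equation}\label{eq:incr}
|\langle\zeta_i-\zeta_{i+1},\zeta_k\rangle|\leq L^2d_id_k\qquad\text{for all }i,k\geq0.
\end{equation}

\medskip\noindent\emph{Step 3: the sequence $(\zeta_i)$ is Cauchy.}
Put
\[
\varepsilon_m=\big(\|\xi_m\|^2-a\big)+2L^2\sum_{i\geq m}d_i^2.
\]
This tends to $0$ by \eqref{eq:l2}. Let $m<n$ and choose $k\in\{m,\dots,n\}$ for which $d_k$ is smallest. Let $j\in\{m,n\}$. Telescoping between $j$ and $k$ and using \eqref{eq:incr}, we get
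\[
|\langle\zeta_j-\zeta_k,\zeta_k\rangle|\leq L^2\sum_{i=m}^{n-1}d_id_k\leq L^2\sum_{i\geq m}d_i^2.
\]
Both $\|\zeta_j\|^2$ and $\|\zeta_k\|^2$ lie between $a$ and $\|\xi_m\|^2$. Therefore
\[
\|\zeta_j-\zeta_k\|^2=\|\zeta_j\|^2-\|\zeta_k\|^2-2\operatorname{Re}\langle\zeta_j-\zeta_k,\zeta_k\rangle\leq\varepsilon_m.
\]
It follows that $\|\zeta_m-\zeta_n\|\leq2\sqrt{\varepsilon_m}$.

\medskip
Let $\zeta$ be the limit of $(\zeta_i)$. We have $D(\zeta)=\lim d_i=0$, so $\zeta$ is $G$-invariant and hence zero. Finally, $\|\xi_n\|=\|\zeta_n\|\to0$.
\end{proof}

We now bring in the factorization.

\begin{corollary}\label{cor:decay}
Suppose that the family factorizes and is generating. Let $\pi$ be a representation without non-zero invariant vectors, let $o$ be a vertex and let $\xi\in\Hr^{U_o}$. Then $\|P_y\xi\|\to0$ as $y$ leaves every finite set of vertices.
\end{corollary}

\begin{proof}
Suppose that $\|P_y\xi\|\geq\varepsilon>0$ for infinitely many vertices $y$. Consider the set of simple paths $(x_0,\dots,x_n)$ such that $x_0=o$ and $\|P_{x_n}\cdots P_{x_0}\xi\|\geq\varepsilon$. By Lemma \ref{lem:proj}, this set is infinite. Since projections are contractions, it is closed under taking initial segments. As $\Gamma$ is locally finite, K\"onig's lemma provides an infinite simple path all of whose initial segments belong to the set. This contradicts Proposition \ref{prop:main}.
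\end{proof}

\subsection{From weak mixing to mixing}

Corollary \ref{cor:decay} only concerns $U_o$-invariant vectors. We reach all vectors by the classical device of passing to $\pi\otimes\overline\pi$.

\begin{proposition}\label{prop:weak}
If the family factorizes and is generating, then every weakly mixing representation $\pi$ of $G$ is mixing.
\end{proposition}

\begin{proof}
Let $\rho$ be the representation of $G$ by conjugation on the Hilbert--Schmidt operators of $\Hr$, with norm $\|\cdot\|_2$. If $A\neq0$ were $\rho$-invariant, the eigenspace of $A^*A$ for a non-zero eigenvalue would be a non-zero finite-dimensional subrepresentation of $\pi$. So $\rho$ has no non-zero invariant vector.

Fix a vertex $o$. Let $E\subseteq\Hr$ be a finite-dimensional $U_o$-invariant subspace and let $p$ be the orthogonal projection onto $E$. Then $p$ is fixed by $\rho(U_o)$, and $\rho(g)p$ is fixed by $\rho(U_{go})$. With the projections $P_y$ taken in $\rho$, we obtain
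\[
\|p\,\pi(g)\,p\|_2^2=\langle\rho(g)p,p\rangle=\langle\rho(g)p,P_{go}\,p\rangle\leq\|p\|_2\,\|P_{go}\,p\|_2.
\]
When $g$ leaves every compact set, $go$ leaves every finite set. By Corollary \ref{cor:decay}, the coefficient $g\mapsto\langle\pi(g)\xi,\eta\rangle$ therefore vanishes at infinity for all $\xi,\eta\in E$. By the Peter--Weyl theorem, the subspaces $E$ form a directed family with dense union. Every matrix coefficient of $\pi$ is thus a uniform limit of functions vanishing at infinity.
\end{proof}

\subsection{Open subgroups}\label{sec:open}

It remains to relate the generating condition to the open subgroups of $G$.

\begin{lemma}\label{lem:gen}
Suppose that every proper open subgroup of $G$ is compact and that $G$ has no compact open normal subgroup. Then the family is generating.
\end{lemma}

\begin{proof}
The only open normal subgroup of $G$ is $G$ itself. The kernel of the modular function is open and normal, so $G$ is unimodular. Let $\mu$ be a Haar measure. For a finite or infinite path $\gamma$, let $K_\gamma$ be the open subgroup generated by the $U_x$ with $x$ in $\gamma$.

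We use the following consequence of K\"onig's lemma twice. Given a set of simple paths of unbounded lengths, there is an infinite simple path each of whose initial segments is a $G$-translate of an initial segment of a path in the set. To see this, first translate the paths so that they start in a fixed finite set.

Suppose that the family is not generating. We then obtain an infinite simple path $\gamma$ such that $K_\gamma$ is an increasing union of proper open subgroups. Since $G$ is compactly generated, $K_\gamma$ is proper, and hence compact. The measure $\mu(K_\gamma)$ is an integer multiple of some $\mu(U_x)$, and $\mu(U_x)$ takes finitely many values. Among all infinite simple paths with $K_\gamma$ compact, we may therefore choose one, say $\gamma=(x_i)_{i\geq0}$, for which $K=K_\gamma$ has minimal measure.

We claim that there is an $r$ such that $K_\beta=K$ for every subpath $\beta$ of $\gamma$ of length $r$. Otherwise, $\gamma$ has arbitrarily long subpaths $\beta$ with $\mu(K_\beta)\leq\mu(K)/2$. By unimodularity, we then obtain an infinite simple path $\gamma'$ with $\mu(K_{\gamma'})\leq\mu(K)/2$. An open subgroup of finite measure is compact, so this contradicts the choice of $\gamma$.

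The group $G$ has finitely many orbits on paths of length $r$. Hence there are an index $i$, infinitely many indices $j$, and elements $h_j\in G$ sending $(x_i,\dots,x_{i+r})$ to $(x_j,\dots,x_{j+r})$. By the claim, each $h_j$ normalizes $K$. The vertices $h_jx_i=x_j$ are distinct, so the open subgroup $N_G(K)$ is not compact. It thus equals $G$, and $K$ is a compact open normal subgroup. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The last assertion is Proposition \ref{prop:weak}.

${\rm(3)}\Rightarrow{\rm(1)}$. A finite-dimensional representation of $G$ has open kernel, because $G$ has arbitrarily small open subgroups while a Lie group has no small subgroups. Its image is therefore a finitely generated linear group, which is residually finite by Mal'cev's theorem. Since $G$ has no proper open subgroup of finite index, the image is trivial. Consequently, a representation without non-zero invariant vectors is weakly mixing, and it is mixing by Proposition \ref{prop:weak}.

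${\rm(1)}\Rightarrow{\rm(2)}$. Let $O$ be a proper open subgroup. Project the indicator function of the coset $O$ onto the orthogonal complement of the $G$-invariant vectors in $\ell^2(G/O)$. The result is a non-zero $O$-invariant vector in a representation without non-zero $G$-invariant vectors. Its diagonal coefficient vanishes at infinity and is a non-zero constant on $O$. Hence $O$ is compact.

${\rm(2)}\Rightarrow{\rm(3)}$, when $G$ has no compact open normal subgroup. The family is generating by Lemma \ref{lem:gen}. An open subgroup of finite index is non-compact, and so equals $G$.
\end{proof}

\part{Applications}

\section{Groups of automorphisms of trees with the property ${\rm IP}_k$}\label{chap:trees}

This chapter proves Theorems \ref{thmB} and \ref{thmC}. Throughout, $T$ is a locally finite tree and $G$ is a closed subgroup of $\Aut(T)$.

\subsection{Preliminaries}

Edges are unoriented. Removing an edge $e$ splits the vertices of $T$ into two \textbf{half-trees}. We write $e^{(r)}$ for the set of vertices at distance at most $r$ from an endpoint of $e$, and $\Fix_G(A)$ for the pointwise fixator of a set $A$ of vertices. The \textbf{local action} at a vertex $v$ is the permutation group induced by $G_v$ on the edges containing $v$. An automorphism is \textbf{hyperbolic} if it translates a line of $T$ non-trivially. For a given $k\geq1$, we put
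\[
U_e=\Fix_G(e^{(k-1)}).
\]

\begin{definition}[\cite{BEW15}]\label{def:IPk}
The group $G$ satisfies ${\rm IP}_k$ if, for every edge $e$ with half-trees $T^-$ and $T^+$,
\[
U_e=\big(U_e\cap\Fix_G(T^-)\big)\big(U_e\cap\Fix_G(T^+)\big).
\]
\end{definition}

The two factors commute, since they have disjoint supports. By \cite[Proposition 5.3]{BEW15}, ${\rm IP}_k$ implies ${\rm IP}_{k'}$ for all $k'\geq k$.

\subsection{Factorization of the family of fixators}

The next lemma is the form of Ol'shanskii's factorization that we need. It is a close relative of the inclusions proved for ${\rm IP}_k$ in \cite[Chapter 4]{Sem23}.

\begin{lemma}\label{lem:tree}
Suppose that $G$ satisfies ${\rm IP}_k$, and let $e$ be an edge with half-trees $T^-$ and $T^+$. Then
\[
U_e\subseteq\Big(\bigcap_{f\subseteq T^-}U_f\Big)\Big(\bigcap_{f\subseteq T^+}U_f\Big),
\]
where $f$ runs over the edges with both endpoints in the indicated half-tree.
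\end{lemma}

\begin{proof}
If $f\subseteq T^-$, a geodesic from an endpoint of $f$ to a vertex of $T^+$ crosses $e$. Hence $f^{(k-1)}\subseteq T^-\cup e^{(k-1)}$, and so $U_e\cap\Fix_G(T^-)\leq U_f$. The same holds on the other side, and ${\rm IP}_k$ gives the inclusion.
\end{proof}

Let $T'$ be a $G$-invariant subtree with at least one edge and with finitely many orbits of edges. Let $\Gamma(T')$ be the graph whose vertices are the edges of $T'$, two distinct edges being adjacent when they share an endpoint. Together with the subgroups $U_e$, which are still defined using balls in $T$, it forms a covariant family.

\begin{corollary}\label{cor:tree}
If $G$ satisfies ${\rm IP}_k$, the family $(\Gamma(T'),(U_e))$ factorizes.
\end{corollary}

\begin{proof}
Any two edges of $T'$ are the first and last terms of the sequence $e_0,\dots,e_n$ of edges of a geodesic. For $0<i<n$, the edges $e_0$ and $e_{i+1}$ lie on opposite sides of $e_i$. Lemma \ref{lem:tree} gives $U_{e_i}\subseteq U_{e_0}U_{e_{i+1}}$, and Remark \ref{rem:ols} applies.
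\end{proof}

\begin{proof}[Proof of the equivalence in Theorem \ref{thmB}]
The proof of ${\rm(1)}\Rightarrow{\rm(2)}$ in Theorem \ref{thmA} is valid in any t.d.l.c.\ group. Conversely, suppose that every proper open subgroup of $G$ is compact. Let $h\in G$ be hyperbolic and let $v$ be a vertex. The open subgroup $\langle G_v,h\rangle$ is not compact, so it equals $G$. The union $T'$ of the $G$-translates of the segment $[v,hv]$ is therefore connected. It is an invariant subtree with finitely many orbits of edges, and Corollary \ref{cor:tree} provides a family that factorizes.

Suppose that $N$ is a compact open normal subgroup of $G$. Then $N\langle h^2\rangle$ is a non-compact open subgroup, so it contains $h$. An odd power of $h$ then lies in the compact group $N$, which is impossible. Theorem \ref{thmA} now shows that $G$ has the Howe--Moore property and that the family is generating.
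\end{proof}

\subsection{Mixing of all orders}

We now prove the last assertion of Theorem \ref{thmB}, in the following explicit form.

\begin{proposition}
Let $G$ be as in Theorem \ref{thmB}, with all proper open subgroups compact. Let $G$ act ergodically on a standard probability space $(Z,m)$, preserving $m$, and let $\pi$ be the associated representation on $L^2(Z,m)$. Then, for all $f_1,\dots,f_r\in L^\infty(Z,m)$,
\[
\int_Z\prod_{i=1}^r\pi(g_i)f_i\,\mathrm dm\longrightarrow\prod_{i=1}^r\int_Zf_i\,\mathrm dm
\]
as all the elements $g_i^{-1}g_j$ with $i\neq j$ tend to infinity.
\end{proposition}

\begin{proof}
Let $T'$ be as in the previous proof and fix an edge $o$ of $T'$. As $k\to\infty$, the averages $P_of_i$ converge to $f_i$ in $L^2$ and remain bounded by $\|f_i\|_\infty$. Since we may increase $k$, we can assume that each $f_i$ is $U_o$-invariant. By multilinearity, it is enough to prove convergence to $0$ when $r\geq2$ and each $f_i$ has integral zero.

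Let $y_i$ be the midpoint of the edge $g_io$, and let $\ell$ be the smallest of the distances $d(y_i,y_j)$ with $i\neq j$. We may assume that $\ell\geq4$ and, after renumbering, that $d(y_1,y_r)$ is the largest of these distances. For $j\geq2$, let $z_j$ be the point of $[y_1,y_r]$ closest to $y_j$. Maximality gives $d(z_j,y_j)\leq d(z_j,y_1)$, so $d(y_1,z_j)\geq\ell/2$. Let $e$ be the edge on $[y_1,y_r]$ whose midpoint is at distance $\lfloor\ell/2\rfloor-1$ from $y_1$. Then $g_1o$ lies on one side of $e$, and all the other edges $g_jo$ lie on the opposite side.

Put $\xi=\pi(g_1)f_1$ and $\eta=\prod_{j\geq2}\pi(g_j)f_j$. By Lemma \ref{lem:tree}, each element of $U_e$ is a product $ab$, where $a$ fixes $\eta$ and $b$ fixes $\xi$. Hence
\[
\Big|\int_Z\xi\eta\,\mathrm dm\Big|=\Big|\int_Z(P_e\xi)\,\eta\,\mathrm dm\Big|\leq\|P_{g_1^{-1}e}f_1\|\prod_{j\geq2}\|f_j\|_\infty.
\]
The distance from $g_1^{-1}e$ to $o$ tends to infinity with $\ell$. We conclude by Corollary \ref{cor:decay}, applied to the functions of integral zero in $L^2(Z,m)$.
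\end{proof}

\subsection{The groups of Burger and Mozes}\label{sec:BM}

For $k=1$, condition (3) of Theorem \ref{thmA} can be checked by hand. The group theory involved is close to that of \cite{CDM11}, and we give it in full.

\begin{proof}[Proof of Theorem \ref{thmC}]
Since $G$ is type-preserving and edge-transitive, its local actions are transitive and $U_e=G_e$. For every edge $e=\{v,w\}$, we have $G=G_v*_{G_e}G_w$ by \cite[I.4.1]{Ser80}.

Suppose that the local action at $v$ is imprimitive. There is then a subgroup $A$ with $G_e\lneq A\lneq G_v$. By the normal form in amalgams, the open subgroup $\langle A,G_w\rangle=A*_{G_e}G_w$ meets $G_v$ in $A$ and contains a hyperbolic element. It is thus proper and non-compact. Suppose next that the local action at $v$ is regular. Then $G_e$ is normal in $G_v$, and the quotient map $G_v\to G_v/G_e$ extends to a homomorphism on $G$ that is trivial on $G_w$. Its kernel is a proper open subgroup of finite index. In both cases, $G$ fails to have the Howe--Moore property.

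Suppose now that both local actions are primitive and not regular. The family $(\Gamma(T),(G_e))$ factorizes by Corollary \ref{cor:tree}. We verify the two parts of condition (3).

Among the edges containing a vertex $v$, having the same stabilizer is a $G_v$-invariant equivalence relation. It is not the universal relation, because the local action is not regular. By primitivity, it is the equality relation. Two distinct edges at $v$ therefore have distinct stabilizers. These are maximal subgroups of $G_v$, so together they generate $G_v$.

Let $R=\max(d_0,d_1)$, let $(e_0,\dots,e_R)$ be a simple path of $\Gamma(T)$, and let $v_i$ be the common endpoint of $e_{i-1}$ and $e_i$. No vertex lies on $R+1$ edges, so $v_i\neq v_{i+1}$ for some $i$. These two vertices are the endpoints of $e_i$. The subgroup generated by $G_{e_{i-1}}$, $G_{e_i}$ and $G_{e_{i+1}}$ contains $G_{v_i}$ and $G_{v_{i+1}}$, and hence equals $G$. The family is thus generating.

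Finally, an open subgroup of finite index contains an open normal subgroup $N$, and $N$ contains $\Fix_G(X)$ for some finite subtree $X$. The group $G$ has two orbits of half-trees, and both are represented among the half-trees containing $X$: consider two consecutive edges on a ray leaving $X$. Hence $N$ contains the fixator of every half-tree. By ${\rm IP}_1$ it contains every $G_e$, so $N=G$. Theorem \ref{thmA} now gives the Howe--Moore property.
\end{proof}

To deduce the corollary stated in the introduction, let $F$ be transitive and generated by its point stabilizers. In particular, $F$ is not regular. By \cite[Section 3.2]{BM00a}, the group $U(F)^+$ is closed, type-preserving and edge-transitive, it satisfies ${\rm IP}_1$, and both its local actions are $F$. Theorem \ref{thmC} therefore applies.

\section{Weyl-transitive groups of automorphisms of buildings}\label{chap:buildings}

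This chapter proves Theorem \ref{thmD}. We keep the notation of its statement.

\subsection{Preliminaries}

We follow \cite[Chapters 5 and 6]{AB08}. Let $\delta$ be the $W$-valued distance on the chambers of $\Delta$ and let $\ell$ be the length function of $(W,S)$. Two chambers $c,c'$ are \textbf{$s$-adjacent} if $\delta(c,c')=s\in S$. We let $\Gamma$ be the resulting graph on the chambers. The \textbf{$J$-residue} of $c$ is the set of chambers $c'$ with $\delta(c,c')\in W_J$, and an \textbf{$s$-panel} is an $\{s\}$-residue. Our assumptions on $\Delta$ mean that every panel is finite and has at least three chambers. A $J$-residue is then finite if and only if $W_J$ is finite.

We use two standard facts:
\begin{itemize}
\item Along a shortest path $(c_0,\dots,c_n)$ of $\Gamma$, we have $\ell(\delta(c_0,c_i))=i$.
\item If $\delta(c,c')=w$, $\delta(c',c'')=s$ and $\ell(ws)=\ell(w)+1$, then $\delta(c,c'')=ws$. Without the condition on lengths, $\delta(c,c'')\in\{w,ws\}$.
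\end{itemize}
The action of $G$ is \textbf{Weyl-transitive} if, for each $w\in W$, it is transitive on the pairs $(c,c')$ with $\delta(c,c')=w$. The subgroups $U_c=G_c$ then form a covariant family. Since $W$ is infinite, $G$ is non-compact.

\subsection{Factorization of the family of chamber stabilizers}

The first lemma restates the familiar multiplication rule for Bruhat cells along a reduced word.

\begin{lemma}\label{lem:b1}
The family $(\Gamma,(G_c))$ factorizes.
\end{lemma}

\begin{proof}
Let $(c_0,\dots,c_n)$ be a shortest path and let $0<i<n$. Put $w=\delta(c_0,c_i)$ and $s=\delta(c_i,c_{i+1})$, so that $\delta(c_0,c_{i+1})=ws$ and $\ell(ws)=\ell(w)+1$. For $g\in G_{c_i}$ we have $\delta(c_i,gc_{i+1})=s$, and therefore $\delta(c_0,gc_{i+1})=ws$. Weyl-transitivity gives $b\in G_{c_0}$ with $bc_{i+1}=gc_{i+1}$. Hence $g\in G_{c_0}G_{c_{i+1}}$, and Remark \ref{rem:ols} applies.
\end{proof}

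\begin{lemma}\label{lem:b2}
If $(W,S)$ is minimal non-spherical, the family $(\Gamma,(G_c))$ is generating.
\end{lemma}

\begin{proof}
The residues of type $J\subsetneq S$ are finite and fall into finitely many $G$-orbits. Let $R$ be the largest of their cardinalities and let $(c_0,\dots,c_R)$ be a simple path. It lies in no such residue, so every $s\in S$ equals $\delta(c_i,c_{i+1})$ for some $i$. Let $O$ be the subgroup generated by $G_{c_0},\dots,G_{c_R}$.

Let $\mathcal P$ be the panel containing $c_i$ and $c_{i+1}$. The group $G_{c_i}$ is transitive on $\mathcal P-\{c_i\}$, and $G_{c_{i+1}}$ is transitive on $\mathcal P-\{c_{i+1}\}$. Since $\mathcal P$ contains a third chamber, it lies in a single $O$-orbit. The orbit $Oc_0$ thus contains all the $c_i$, and it contains an $s$-panel for every $s\in S$. As $O$ is type-preserving and transitive on this orbit, the orbit contains every panel that it meets. By connectedness, $O$ is transitive on chambers. It also contains $G_{c_0}$, so $O=G$.
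\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Under (i), the family factorizes and is generating by Lemmas \ref{lem:b1} and \ref{lem:b2}. Theorem \ref{thmA} shows that weakly mixing representations are mixing, and that $G$ has the Howe--Moore property if (ii) also holds.

Conversely, suppose that $G$ has the Howe--Moore property. Its proper open subgroups are compact, which gives (ii). Let $J\subsetneq S$. The stabilizer of a $J$-residue is a proper open subgroup of $G$, and it is transitive on that residue. It is compact, so the residue is finite. Hence $W_J$ is finite, which gives (i).
\end{proof}

\end{document}
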